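# Severe inconsistency and limit laws for the number of clusters in Pitman–Yor process mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller and Harrison showed that when a Dirichlet or Pitman–Yor process mixture is fitted to data from a mixture with $t$ components, the posterior probability of $t$ clusters stays bounded away from one. We show that under mild conditions it tends to zero almost surely, and we determine where the posterior goes. For Dirichlet process mixtures of the standard families, including multivariate Gaussians with unrestricted covariance, the number of surplus clusters is asymptotically Poisson, with mean an explicit multiple of $\log n$. With a gamma prior on the concentration parameter it has a nondegenerate negative binomial limit, which proves a conjecture of Miller and Harrison. When $t\ge2$, no prior on this parameter gives consistency. For Pitman–Yor mixtures of Gaussians with positive discount and a normal–Wishart base measure, the number of clusters grows only like a power of $\log n$ and has a gamma limit.

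## 1. Introduction

### 1.1. A motivating example

Suppose that measurements come from $t$ normal populations with unit variance. An analyst who does not know $t$ fits a Dirichlet process mixture (DPM) with concentration parameter $\vartheta$, and reports the posterior on the number of clusters $T_n$ among the $n$ observations. Miller and Harrison (2014) proved that
$$\limsup_{n\to\infty}\,p(T_n=t\mid X_{1:n})<1\quad\text{with probability }1 .$$
This does not say whether the posterior is almost right or entirely wrong. Nor does it cover the usual remedy, a prior on $\vartheta$. Miller and Harrison conjectured that inconsistency can survive the remedy, whereas Ascolani et al. (2023) found kernels for which it succeeds.

We answer both questions. In this example, with $\vartheta$ fixed, the posterior probability of $t$ is $n^{-\vartheta/2+o_P(1)}$, and there are about $\frac{\vartheta}{2}\log n$ surplus clusters. With an exponential prior on $\vartheta$, the probability converges to $2^{-t}$. An analyst with three populations and unlimited data gives the right answer probability one in eight.

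### 1.2. Overview of results

The following corollary collects the main special cases. We write $(x)_j=x(x+1)\cdots(x+j-1)$.

**Corollary 1.1.** *Consider a Pitman–Yor process mixture with discount $\sigma$, concentration $\vartheta$, a conjugate base measure, and components from one of these families: multivariate normal (covariance known or unknown), exponential, gamma, log-normal, Weibull with fixed shape, Poisson, or negative binomial with fixed shape. Let the data be i.i.d. from a mixture of $t$ distinct members of the family.*

1. *If $\sigma\ge0$, then $p(T_n=j\mid X_{1:n})\to0$ almost surely for every $j$. If $\sigma<0$ and $\vartheta=N|\sigma|$ with $N\ge t$, then $p(T_n=N\mid X_{1:n})\to1$ almost surely.*

*For the remaining statements, exclude gamma mixtures in which two true components have equal rates and shapes differing by exactly one. There are a constant $\kappa\in(0,\frac12]$, given in Section 5, and numbers $\Lambda_n\sim\kappa\log n$ such that the following hold in probability.*

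2. *If $\sigma=0$, the total variation distance between the posterior of $T_n-t$ and $\mathrm{Poisson}(\vartheta\Lambda_n)$ tends to zero, and $p(T_n=t\mid X_{1:n})=n^{-\vartheta\kappa+o_P(1)}$.*
3. *If $\sigma=0$ and $\vartheta=\vartheta_n$ is bounded and decays at most polynomially, the posterior is consistent if and only if $\vartheta_n\log n\to0$.*
4. *If $\sigma=0$ and $\vartheta$ has a gamma prior with shape $a$, then for every $j\ge0$,*
$$p(T_n=t+j\mid X_{1:n})\to\frac{(t+a-1)_j}{j!}\,\kappa^j(1-\kappa)^{t+a-1}.$$
*If $t\ge2$, the posterior is inconsistent under every prior on $\vartheta$.*
5. *Let $\sigma>0$, and take normal components on $\mathbb R^d$ with a normal–Wishart base measure having $n_0$ degrees of freedom. The posterior of $\beta_nT_n$ converges to $\mathrm{Gamma}(t+\vartheta/\sigma,1)$, for certain $\beta_n\asymp(\log n)^{-(n_0-d+1)/2}$.*

This follows from Theorems 3.2 and 4.3–4.5 and Proposition 5.1. Conjugacy is not needed for items 1–4. Item 1 also holds for binomial and multinomial components.

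### 1.3. Discussion / related work

The closest result is due to Ascolani (2026). For DPMs of smooth location kernels on a compact parameter set, with $\vartheta$ above an unspecified threshold, he shows that $T_n$ lies between two constant multiples of $\log n$ with posterior probability tending to one. He also obtains the rate $n^{-1/2+o(1)}$ for the surplus mass, and a lower bound on the marginal likelihood that the first step of Section 7.1 generalizes; see also Hairault et al. (2022). We obtain the constant and the limit law for every $\vartheta$, and we need neither compactness nor a location family. His assumptions cover some kernels, such as Student's $t$, for which we have not checked ours.

Miller and Harrison (2013) proved $p(T_n=1\mid X_{1:n})\to0$ in probability for standard normal data and kernels of known variance. Yang et al. (2019) bounded ratios of successive posterior probabilities for such kernels. Alamichel et al. (2024) extended the 2014 theorem to other partition priors.

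The consistency theorems of Ascolani et al. (2023) concern kernels with bounded support, or constant data, so they do not conflict with item 4. Ohn and Lin (2023) showed that a decreasing $\vartheta_n$ prevents gross overestimation, and Zeng et al. (2023) noted that exact recovery remained open. Item 3 gives the threshold.

Several ideas below are borrowed. Splitting off small clusters is the method of Miller and Harrison (2014), and the Poisson representation is a variant of Proposition 21 of Pitman and Yor (1997). Estimating a singular marginal likelihood by a prior volume follows Rousseau and Mengersen (2011) and Watanabe (2009). Normal and gamma mixtures are only weakly identifiable, and the excluded gamma mixtures have singular Fisher information (Ho and Nguyen, 2016). We handle weak identifiability by an anti-concentration bound for randomly placed components, Lemma 6.2.

Our results have limits. Unlike the 2014 theorem, they require the data distribution to be in the support of the model. The limit laws hold in probability, and they do not cover finite sample spaces or the excluded gamma mixtures. For $\sigma>0$ we treat two tail regimes, and in one of them we find only the order of $T_n$.

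### 1.4. Intuition for the result

The data cannot detect a spurious component at $\theta$ until it accounts for some number $s_n(\theta)$ of observations. Typically $s_n(\theta)\approx\sqrt n$, but the threshold is smaller if the component has heavier tails than the truth. Below the threshold the posterior follows the prior, and above it spurious components are suppressed. A Dirichlet process has about $\vartheta/i$ clusters of size $i$, so about $\vartheta\int\log s_n\,d\pi$ spurious clusters survive, where $\pi$ is the base measure.

A prior on $\vartheta$ lets the posterior push $\vartheta$ down, but only to order $1/\log n$. At that order the mean number of spurious clusters is still bounded away from zero.

### 1.5. Organization of the paper

Section 2 defines the model. Section 3 proves the almost sure theorem. Section 4 states the limit theorems, and Section 5 applies them to the standard families. Section 6 contains the inequalities from which the limit theorems are derived in Section 7. The conditions are verified in the Appendix.

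## 2. Model distribution

### 2.1. Pitman–Yor mixtures

Let $\{p_\theta:\theta\in\Theta\subset\mathbb R^k\}$ be jointly measurable densities on $\mathcal X\subset\mathbb R^d$, with laws $P_\theta$. Let $\pi$ be a prior density on $\Theta$, and put $m(x_J)=\int\prod_{l\in J}p_\theta(x_l)\,\pi(\theta)\,d\theta$.

An unordered partition $A$ of $\{1,\dots,n\}$ into $j$ clusters has prior probability
$$V_n(j)\prod_{i=1}^j(1-\sigma)_{|A_i|-1},\qquad V_n(j)=\frac{\prod_{i=1}^{j-1}(\vartheta+i\sigma)}{(\vartheta+1)_{n-1}}.$$
Here either $\sigma\in[0,1)$ and $\vartheta>-\sigma$, or $\sigma<0$ and $\vartheta=N|\sigma|$ for a positive integer $N$. Each cluster draws a parameter from $\pi$, and its observations are i.i.d. given that parameter. For a DPM with a prior $\Pi$ on $\vartheta$, take $\sigma=0$ and $V_n(j)=\int\vartheta^j/(\vartheta)_n\,\Pi(d\vartheta)$.

The data are i.i.d. from $P_0$, with density $f_0$. The symbols $\mathbb E_0$, $o_P$ and $O_P$ refer to this law. In every case
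$$p(T_n=j\mid X_{1:n})\propto V_n(j)W_n(j),\qquad W_n(j)=\sum_{|A|=j}\frac{\prod_i(1-\sigma)_{|A_i|-1}\,m(X_{A_i})}{\prod_lf_0(X_l)}.\tag{2.1}$$

An *atom* is a pair $(w,\theta)$ consisting of a weight and a location. For a finite discrete measure $G$ on $\Theta$, let $|G|$ be its mass, $\bar G=G/|G|$, $P_G=\int P_\theta\,dG$ and $f_G=\int p_\theta\,dG$. Put $\ell_\theta=p_\theta/f_0$ and
$$\nu(dw,d\theta)=\frac{w^{-1-\sigma}e^{-w}}{\Gamma(1-\sigma)}\,dw\,\pi(\theta)\,d\theta .$$
For integers $b\ge1$ and real $y\ge0$,
$$\int w^be^{-yw}d\nu=(1-\sigma)_{b-1}(1+y)^{\sigma-b},\qquad \psi(y):=\int(1-e^{-yw})\,d\nu=\frac{(1+y)^\sigma-1}{\sigma},\tag{2.2}$$
with $\psi(y)=\log(1+y)$ when $\sigma=0$. Constants $c,C>0$ may change from line to line.

### 2.2. Poisson representation

Let $\sigma\in[0,1)$. Under $\mathbb P_\tau$, let the atoms of $G$ form a Poisson process with intensity $\tau\nu$. We use the Mecke formula (Last and Penrose, 2017, Theorem 4.4). It says that the expected sum of a nonnegative function over $j$-tuples of distinct atoms is found by integrating the tuple against $(\tau\nu)^j$, the remaining atoms being a fresh copy of $G$.

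For $f\ge0$ define
$$L(f)=e^{-n(\int f-1)}\prod_{l=1}^n\frac{f(X_l)}{f_0(X_l)},\qquad L(G)=L(f_G)=\phi_n(|G|)\prod_{l=1}^n\frac{f_{\bar G}(X_l)}{f_0(X_l)},$$
where $\phi_n(y)=(ye^{1-y})^n\le1$.

Given $G$ and the data, allocate each $X_l$ independently to an atom, with probability proportional to $wp_\theta(X_l)$. Let $T$ be the number of occupied atoms. The Mecke formula and (2.2) give
$$Z_n(\tau,j):=\mathbb E_\tau\big[L(G)\Pr(T=j\mid G,X_{1:n})\big]=C_ne^{-\tau\psi(n)}\big(\tau(n+1)^\sigma\big)^jW_n(j),\tag{2.3}$$
where $C_n=e^n(n+1)^{-n}$. Put $Z_n(\tau)=\mathbb E_\tau L(G)$.

Comparing with (2.1), the posterior probability of $T_n=j$ is proportional to:

- $Z_n(\vartheta,j)$, for a DPM;
- $\int c_n(\tau)Z_n(\tau,j)\,\Pi(d\tau)$, where $c_n(\tau)=\Gamma(n)(n+1)^\tau/(\tau)_n$, for a DPM with a prior on $\vartheta$;
- $\int_0^\infty\tau^{\vartheta/\sigma-1}e^{-\tau/\sigma}Z_n(\tau,j)\,d\tau$, when $\sigma>0$.

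The *contribution* of an event is its share of these unnormalized expressions.

## 3. Inconsistency theorem

**Conditions 3.1.**

1. The prior on the mixing measure gives positive probability to $\{G:\mathrm{KL}(P_0\|P_G)<\epsilon\}$ for every $\epsilon>0$.
2. $P_\theta\ll P_0$ for $\pi$-almost every $\theta$.
3. For each $j$, any sequence of $j$-component mixtures converging weakly to $P_0$ converges in total variation.

Suppose that $P_0$ is a mixture of $t$ components, each in the Kullback–Leibler support of $\pi$, and that $t\le N$ if $\sigma<0$. Then (1) holds, by stick-breaking and convexity of the divergence. Item (3) is automatic when $\mathcal X\subset\mathbb Z^d$.

**Theorem 3.2.** *Consider a Pitman–Yor mixture satisfying Conditions 3.1. For every $j$, except $j=N$ when $\sigma<0$, we have $p(T_n=j\mid X_{1:n})\to0$ with probability $1$.*

*Proof.* We may assume $\vartheta+j\sigma>0$, since otherwise $j>N$ and the probability is zero.

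Label the $j$ clusters in random order, and attach to them independent variables $a_i\sim\mathrm{Gamma}(|A_i|-\sigma,1)$. Put $y=((a_i,\theta_i))_{i\le j}$, let $G_y$ have atoms $(a_i/n,\theta_i)$, and define
$$S(y)=\sum_z\prod_{l=1}^na_{z_l}\ell_{\theta_{z_l}}(X_l),$$
where the sum is over surjections $z:\{1,\dots,n\}\to\{1,\dots,j\}$. By (2.2), $W_n(j)=\frac1{j!}\int S\,d\nu^j$. Given $T_n=j$, the posterior of $y$ is proportional to $S\,d\nu^j$.

*Step 1: typical configurations.* Fix $\eta\in(0,1)$. Call $y$ *good* if $\max_ia_i\ge n/(2j)$ and $f_{G_y}(X_l)\le(1+\eta)f_0(X_l)$ for all but at most $\eta n$ indices $l$. We claim that $p(T_n=j,\ y\text{ not good}\mid X_{1:n})\to0$ almost surely.

Condition 3.1(1) gives $\liminf n^{-1}\log\big(p(X_{1:n})/\prod_lf_0(X_l)\big)\ge0$ almost surely (Schwartz, 1965). By Markov's inequality and Borel–Cantelli, events of model probability $O(e^{-cn})$ therefore have posterior probability tending to zero almost surely.

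By the Chernoff and Hoeffding bounds, outside such an event we have $\max_i\big|a_i-|A_i|\big|\le\epsilon n$ and
$$\Big|\frac1n\sum_lg(X_l)-\int g\,dP_{G_y}\Big|\le(j+1)\epsilon$$
for any fixed finite number of $[0,1]$-valued functions $g$, which may depend on $y$. Taking continuous functions, and using the law of large numbers, places $P_{\bar G_y}$ in any prescribed weak neighborhood of $P_0$. By Condition 3.1(3) we can thus arrange $\|f_{G_y}-f_0\|_1\le\eta^2/4$. The set $\{f_{G_y}>(1+\eta)f_0\}$ then has $P_{G_y}$-measure at most $\eta/2$. Taking $g$ to be its indicator proves the claim.

*Step 2: inserting clusters.* Let $y$ be good, and let $y'=((a'_i,\theta'_i))_{i\le r}$. Then $S(y,y')\ge S(y)\,Q_{n,\eta}(y')$, where
$$Q_{n,\eta}(y')=\min_{|I|\ge(1-\eta)n-j}\ \sum_{B_1,\dots,B_r}\ \prod_{i=1}^r\prod_{l\in B_i}\frac{a_i'\,\ell_{\theta_i'}(X_l)}{(1+\eta)n}$$
and the sum is over disjoint nonempty subsets of $I\subset\{1,\dots,n\}$.

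To see this, take a surjection $z$. Let $I$ consist of the indices where $f_{G_y}\le(1+\eta)f_0$, less the first index in each fiber of $z$. Moving each $B_i$ to the $i$th new label gives a surjection $z'$ onto $j+r$ labels. For fixed $z'$, the sum over the former labels of a moved index $l$ produces a factor at most $nf_{G_y}(X_l)/f_0(X_l)\le(1+\eta)n$. This proves the inequality.

Truncating both $\ell_{\theta'_i}$ and $|B_i|$ at an integer $R$, the law of large numbers gives
$$\liminf_nQ_{n,\eta}(y')\ge\prod_{i=1}^r\sum_{b=1}^R\frac1{b!}\Big(\frac{a_i'\big(\mathbb E_0[\ell_{\theta'_i}\wedge R]-\eta R\big)_+}{1+\eta}\Big)^b.$$
By Fubini's theorem, almost surely this holds for $\nu^r$-almost every $y'$. As $\eta\downarrow0$ and then $R\to\infty$, the right side tends to $\prod_i(e^{a_i'}-1)$, by Condition 3.1(2).

*Step 3: summing.* By symmetry, $W_n(j)$ is $1/(j-1)!$ times the integral of $S$ over the region where $a_1$ is largest, and similarly for $W_n(j+r)$. Inserting atoms with $a'_i\le M<n/(2j)$ keeps $a_1$ largest. Hence
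$$p(T_n=j+r\mid X_{1:n})\ge p(T_n=j,\ y\text{ good}\mid X_{1:n})\prod_{i=j}^{j+r-1}\frac{\vartheta+i\sigma}{i}\int_{\max a'_i\le M}Q_{n,\eta}\,d\nu^r .$$
Sum over finitely many $r$, use Fatou's lemma and Step 1, and let $\eta\downarrow0$ and $M\to\infty$.

If $\sigma\le0$, then $\int(e^w-1)\,d\nu=\infty$, and the term $r=1$ already forces $\limsup p(T_n=j\mid X_{1:n})=0$. If $\sigma>0$, this integral equals $1/\sigma$, and we obtain
$$\limsup_n\,p(T_n=j\mid X_{1:n})\cdot\sum_{r=1}^{r_0}\prod_{i=j}^{j+r-1}\Big(1+\frac{\vartheta}{\sigma i}\Big)\le1\quad\text{for every }r_0 .$$
The summands have order $r^{\vartheta/\sigma}$, and $\vartheta/\sigma>-1$, so the series diverges. ∎

## 4. Limit theorems

From now on $\sigma\in[0,1)$ and $P_0=P_{G_0}$, where $G_0$ has $t$ distinct atoms $(w_i^0,\theta_i^0)$, located in the interior of $\Theta$. Put $D=t(k+1)$. For a signed measure $Q$, let $\|Q\|=\sup_x|Q((-\infty,x])|$ be the Kolmogorov norm.

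**Conditions 4.1.**

1. *Regularity.* Near each $\theta_i^0$, the map $\theta\mapsto\sqrt{p_\theta}$ is continuously differentiable in $L^2$, and $\pi$ is bounded and bounded away from zero. For every $\gamma>0$, $P_{\theta_i^0}(p_\theta<p_{\theta_i^0}/2)=O(|\theta-\theta_i^0|^\gamma)$. The $D$ functions $p_{\theta_i^0}$ and $\partial p_{\theta_i^0}/\partial\theta_h$ are linearly independent.
2. *Identifiability.* For each $K$ there is $c>0$ with the following property. If $G$ has at most $K$ atoms and $\|P_G-P_0\|\le\epsilon\le c$, then $G$ has an atom of weight at least $c$ within $\epsilon^c$ of each $\theta_i^0$.
3. *Independence.* For each $m$ there is $c>0$ such that, for $\theta_1,\dots,\theta_m$ i.i.d. from $\pi$,
$$\Pr\Big(\min_{|a|=1}\Big\|\sum_ia_iP_{\theta_i}\Big\|\le\epsilon\Big)=O(\epsilon^c).$$

To define the detection threshold, put $h(f)=\int f^2/(f_0+f)$ for $f\ge0$. Let $u_n(\theta)$ solve $n\,h(u_np_\theta)=1$, and set
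$$s_n(\theta)=nu_n(\theta),\qquad\Lambda_n=\int\log s_n\,d\pi .$$
Clearly $s_n\ge1$. By Cauchy–Schwarz, $h(f)\ge(\int_Bf)^2/(P_0(B)+\int_Bf)$ for every set $B$. Therefore, if $nP_0(B_n)\le1$,
$$s_n\le2r_n,\qquad\text{where }r_n(\theta)=\min\{\sqrt n,\ 1/P_\theta(B_n)\}.\tag{4.1}$$
The next condition says that this bound is nearly attained for suitable sets $B_n$.

**Condition 4.2.** We have $\Lambda_n/\log n\to\kappa>0$, and there are sets $B_n$ with $nP_0(B_n)\to0$ such that $\Delta_n:=\int\log(2r_n/s_n)\,d\pi=o(\sqrt{\log n})$.

**Theorem 4.3.** *Assume Conditions 4.1 and 4.2. Consider a DPM with concentration $\vartheta_n$, where $n^{-\gamma}\le\vartheta_n\le\gamma$ for some $\gamma>0$. Then*
$$d_{TV}\big(p(T_n-t\in\cdot\mid X_{1:n}),\ \mathrm{Poisson}(\vartheta_n\Lambda_n)\big)\to0\quad\text{in probability.}$$
*For fixed $\vartheta$, $\ \log p(T_n=t\mid X_{1:n})=-\vartheta\Lambda_n+O_P(\Delta_n+\log\log n)$.*

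**Theorem 4.4.** *Assume Conditions 4.1 and 4.2. Consider a DPM with a prior $\Pi$ on $\vartheta\in(0,\infty)$.*

*(a) Suppose that $\Pi$ has all moments finite, and a density asymptotic to $c\vartheta^{a-1}$ as $\vartheta\downarrow0$, where $a>0$. Put $b=t+a-1$. Then for every $j\ge0$,*
$$p(T_n=t+j\mid X_{1:n})\to\frac{(b)_j}{j!}\kappa^j(1-\kappa)^b\quad\text{in probability.}$$

*(b) For arbitrary $\Pi$, there is a deterministic subsequence along which*
$$p(T_n=t\mid X_{1:n})\le\frac1{1+\kappa(t-1)}+o_P(1).$$

**Theorem 4.5.** *Assume Conditions 4.1, and let $\sigma\in(0,1)$.*

*(a) Suppose $\int\chi^{\sigma/2}d\pi<\infty$, where $\chi(\theta)=\int p_\theta^2/f_0$. Then for every $M_n\to\infty$,*
$$p(M_n^{-1}\le T_n/n^{\sigma/2}\le M_n\mid X_{1:n})\to1\quad\text{in probability.}$$

*(b) Suppose $nP_0(B_n)\to0$ and $\beta_n:=\int P_\theta(B_n)^\sigma d\pi\to0$. Define $\tilde s_n$ like $s_n$, with $p_\theta1_{B_n^c}$ in place of $p_\theta$, and suppose $\int\tilde s_n^{-\sigma}d\pi=o(\beta_n)$. Then the posterior of $\beta_nT_n$ converges weakly to $\mathrm{Gamma}(t+\vartheta/\sigma,1)$, in probability.*

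## 5. Application to standard families

Transforming the data bijectively does not change the posterior on partitions. So the log-normal and Weibull families reduce to the normal and exponential families.

We parametrize the normal family by $(\Sigma^{-1}\mu,\Sigma^{-1})$, or by $\mu$ if $\Sigma$ is known. For the other families we use the rate $b$ (exponential), the shape and rate $(a,b)$ (gamma), the mean (Poisson), and the success probability $p$ (negative binomial).

Call $\pi$ *standard* if $\pi\in L^{1+\epsilon}$ for some $\epsilon>0$, $\int|\theta|^2d\pi<\infty$, and $\pi$ is continuous and positive near each $\theta_i^0$. The normal, normal–Wishart, gamma and beta priors are standard. So is the conjugate prior for the gamma family, because it is log-concave.

**Proposition 5.1.** *Consider one of these families, with a standard prior and $P_0$ a finite mixture from the family. Then Conditions 3.1 hold, provided $t\le N$ when $\sigma<0$. Except for the gamma mixtures excluded in Corollary 1.1, Conditions 4.1 and 4.2 also hold, with*
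$$\kappa=\int\min\{\tfrac12,\rho(\theta)\}\,d\pi$$
*and $\rho$ as follows.*

| Family | $\rho(\theta)$ |
|---|---|
| Normal with known $\Sigma$; Poisson | $1$ |
| Normal with unknown $\Sigma$ | $\min_{x\ne0}\max_i\ x^{\mathsf T}\Sigma^{-1}x\,/\,x^{\mathsf T}(\Sigma_i^0)^{-1}x$ |
| Exponential; negative binomial, with $b=-\log(1-p)$ | $b/\min_ib_i^0$ |
| Gamma | $\min\{a/\min_ia_i^0,\ b/\min_ib_i^0\}$ |

*Theorem 4.5(a) applies to the first row when $\pi$ has compact support. Theorem 4.5(b) applies, with $\beta_n\asymp(\log n)^{-\alpha}$, in two cases: the normal family with a normal–Wishart prior, where $\alpha=(n_0-d+1)/2$, and the exponential family with a gamma prior of shape $\alpha$.*

*Proof.* See the Appendix. ∎

## 6. Marginal inequalities

Assume Conditions 4.1, and let $nP_0(B_n)\to0$. Put $\delta=n^{-1/2}$, and take $n$ large throughout.

Let $\mathcal E$ be the event that no observation lies in $B_n$ and that the empirical distribution is within $M\delta$ of $P_0$ in the Kolmogorov norm. Its probability is arbitrarily close to one for large $M$. So a bound on $\mathbb E_0[1_{\mathcal E}\,\cdot\,]$, valid for each $M$, gives a bound in probability. Define
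$$\Phi(G)=\exp\big(-cn\|P_G-P_0\|^2-cnP_G(B_n)\big).$$

**Lemma 6.1.** *For small enough $c$, $\ \mathbb E_0[1_{\mathcal E}L(G)]\le C\Phi(G)+e^{-cn}$.*

*Proof.* The left side is at most $\phi_n(|G|)P_{\bar G}^n(\mathcal E)$. If $|G|\notin[\frac12,2]$, then $\phi_n(|G|)\le e^{-cn}$. Otherwise $\phi_n(|G|)\le e^{-cn(|G|-1)^2}$. Also $P^n_{\bar G}(\mathcal E)$ is at most $e^{-nP_{\bar G}(B_n)}$, and by Hoeffding's inequality it is at most $2e^{-2n(\|P_{\bar G}-P_0\|-M\delta)_+^2}$. Take the geometric mean of these two bounds, and use $\|P_G-P_0\|\le\big||G|-1\big|+\|P_{\bar G}-P_0\|$. ∎

All later estimates of $\Phi$ hold for every $c>0$, so they apply to its positive powers too.

Fix a small $c_0>0$, to be chosen in Lemma 6.3. Let $\mathcal M\subset\mathbb R^D$ be the set of measures $F$ with $t$ atoms $(w_i,\theta_i)$ such that $w_i\in[c_0,2]$ and $|\theta_i-\theta_i^0|\le n^{-c_0}$. A *core* of $G$ is an element of $\mathcal M$ made of atoms of $G$.

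Let $\mathcal V$ be the span of the $D$ functions in Condition 4.1(1). For $F,F'\in\mathcal M$, uniformly,
$$P_F-P_{F'}=\sum_i\big[(w_i-w_i')P_{\theta_i^0}+w_i(\theta_i-\theta_i')\cdot\nabla P_{\theta_i^0}\big]+o(|F-F'|).$$
Hence
$$\|P_F-P_{F'}\|\ge c|F-F'|,\qquad\operatorname{dist}(P_F-P_{F'},\mathcal V)=o(|F-F'|).\tag{6.1}$$
It follows that, for every signed measure $Q$ and every $\epsilon>0$,
$$\nu^t\{F\in\mathcal M:\|P_F-Q\|\le\epsilon\}\le C\epsilon^D,\qquad\int_{\mathcal M}e^{-cn\|P_F-Q\|^2}\nu^t(dF)\le C\delta^D.\tag{6.2}$$

**Lemma 6.2 (Anti-concentration).** *For each integer $\gamma\ge1$ there are $K$ and $C$ with the following property. Let $S$ consist of $K$ i.i.d. atoms drawn from $\nu$ conditioned on $\{w>v\}$. For $\epsilon>0$, put $\xi=\min\{1,\epsilon/(v\wedge1)\}$. Then for every $Q$,*
$$\Pr(\|P_S-Q\|\le\epsilon)\le C\xi^\gamma,\qquad\int_{\mathcal M}\Pr(\|P_F+P_S-Q\|\le\epsilon)\,\nu^t(dF)\le C\epsilon^D\xi^\gamma .$$

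*Proof.* By (6.2) we may assume $\xi<1$. Put $v'=v\wedge1$ and $m=2(\gamma+D)$. Divide the atoms into blocks of size $m$. Call a block *independent* if its locations satisfy $\min_{|a|=1}\|\sum a_iP_{\theta_i}\|>\sqrt\xi$.

By Condition 4.1(3), the probability that no block is independent is $O(\xi^{cK/(2m)})$, which is $O(\xi^\gamma)$ for large $K$. Together with (6.2), this disposes of that case.

Otherwise, choose an independent block. Partition $(v,\infty)$ into intervals of length $v'$. Condition on all the locations, on the weights outside the block, and on the intervals containing the weights inside it. The $m$ free weights then have joint density at most $(C/v')^m$.

For any $Q'$, the weight vectors with $\|P_S-Q'\|\le\epsilon$ form a set of diameter at most $2\epsilon/\sqrt\xi=2v'\sqrt\xi$. This set has probability at most $C\xi^{m/2}$, which proves the first bound.

Under the conditioning, $P_S$ stays in a ball of radius $mv'$. By (6.2), only a set of $F$ of measure $Cv'^D$ can contribute to the integral. Finally, $v'^D\xi^{m/2}=\epsilon^D\xi^\gamma$. ∎

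The lemma applies to a Poisson process as follows. Given that the $(K+1)$th largest weight $w_*$ equals $v$, and given the atoms with weight at most $v$, the $K$ larger atoms are distributed as $S$. Moreover,
$$\mathbb P_\tau(w_*\le v)=\Pr\big(\mathrm{Poisson}(\tau\bar\nu(v))\le K\big),\qquad\bar\nu(v):=\nu(w>v).\tag{6.3}$$
For $v\le1$, we have $\bar\nu(v)=\log(1/v)+O(1)$ if $\sigma=0$, and $\bar\nu(v)\asymp v^{-\sigma}$ if $\sigma>0$.

**Lemma 6.3.** *For each $\gamma$, one can choose $c_0$ so that $\mathbb E_\tau[\Phi(G);\,G\text{ has no core}]=O(n^{-\gamma})$, uniformly in $\tau\le\log^2n$.*

*Proof.* We may restrict attention to $\|P_G-P_0\|\le\delta\log n$. Put $v=n^{-1/8}$. By Lemma 6.2, with $K$ large, the case $w_*>v$ has probability $O(n^{-\gamma})$.

By Chernoff's bound, the atoms of weight at most $v$ have total mass at most $v^{(1-\sigma)/2}$, except with probability $\exp(C\tau v^{-\sigma}-v^{-(1+\sigma)/2})$. In the remaining case, Condition 4.1(2) applied to the $K$ largest atoms produces a core. ∎

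Let $G_+$ and $G_-$ consist of the atoms of $G$ with $w>\delta$ and $w\le\delta$, respectively. They are independent.

**Lemma 6.4.** *For each $\gamma$ there are $K$ and $C$ such that, for every $Q$,*
$$\mathbb E_\tau\big[e^{-cn\|P_{G_+}-Q\|^2};\,G_+\text{ has a core}\big]\le C\tau^t\delta^D\times\begin{cases}(1+\tau\log n)^K\delta^\tau,&\sigma=0,\ \tau\le\gamma-1,\\(1+\tau\delta^{-\sigma})^{-\gamma},&\sigma>0,\ \tau\le\log^2n.\end{cases}$$

*Proof.* Remove a core by the Mecke formula. Apply Lemma 6.2 to the remaining process with $\epsilon=i\delta$, using (6.2) instead when $w_*\le\epsilon$. Sum over $i\ge1$ against $e^{-c(i-1)^2}$. The left side is then at most
$$C\tau^t\delta^D\,\mathbb E_\tau\min\Big\{1,\frac{\delta}{w_*\wedge1}\Big\}^\gamma\le C\tau^t\delta^D\Big(\delta^\gamma+\sum_{i\ge0:\,2^i\delta\le1}2^{-i\gamma}\,\mathbb P_\tau(w_*\le2^i\delta)\Big).$$
By (6.3), the last probability is at most $C(1+\tau\log n)^K(2^i\delta)^\tau$ when $\sigma=0$. When $\sigma>0$, it is at most $C2^{i\sigma\gamma}(1+\tau\delta^{-\sigma})^{-\gamma}$. Both series converge, and the term $\delta^\gamma$ is absorbed. ∎

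We turn to the undetectable atoms. Put $U(G)=\sum w/u_n(\theta)$, summed over the atoms of $G$. Since $h$ is convex and $h(0)=0$,
$$n\,h(f_G)\le U(G)\quad\text{whenever }U(G)\le1.\tag{6.4}$$

**Lemma 6.5.** *Suppose that $G$ has a core $F$, and that $f\ge0$ satisfies $n\,h(f)\le\eta\le1$. Then*
$$\mathbb E_0|L(f_G+f)-L(f_G)|\le C(\sqrt\eta+\delta).$$
*Label each observation by its atom if it is allocated to $G-F$, and by $0$ otherwise. The same bound holds for the expected $\ell^1$ distance between $L(f_G+f)$ and $L(f_G)$ multiplied by the respective conditional laws of the labels.*

*Proof.* Let $E=\{f_F<c_0f_0/4\}$ and $E_i=\{p_{\theta_i}<p_{\theta_i^0}/2\}$, where the $\theta_i$ are the locations of $F$. On $E$ we have $f_0\le2\sum_ip_{\theta_i^0}1_{E_i}$. So $P_0(E)=O(n^{-2})$, by Condition 4.1(1). Using $f\le f_0+2f^2/(f_0+f)$ on $E$, we get
$$\int\big(\sqrt{f_F+f}-\sqrt{f_F}\big)^2\le\int\frac{f^2}{f_F+f}\le Ch(f)+Cn^{-2}.$$
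The two unnormalized densities of a labeled observation differ only at label $0$, where they are $f_F+f$ and $f_F$. After normalization, their $n$-fold products are therefore within $C(\sqrt\eta+\delta)$ in $L^1$.

Finally, $\int f\le2\sqrt\eta\,\delta$ by Cauchy–Schwarz, and $\phi_n$ has Lipschitz constant $O(\sqrt n)$. So the two prefactors differ by $O(\sqrt\eta)$. ∎

**Lemma 6.6.** *For small $\eta>0$, the set $\mathcal B_\eta=\{F:|F-G_0|\le\eta\delta\}$ has $\nu^t$-measure at least $c(\eta\delta)^D$. Take any nonrandom probability distribution on pairs $(F,G')$ with $F\in\mathcal B_\eta$ and $U(G')\le\eta^2$. The average of $L(F+G')$ under it is at least $\frac12$ with probability at least $1-C(\eta+\delta)$.*

*Proof.* Condition 4.1(1) gives the volume bound. It also gives $\|\sqrt{f_F}-\sqrt{f_0}\|_2\le C\eta\delta$, and hence $\mathbb E_0|L(F)-1|\le C\eta$. By (6.4) and Lemma 6.5, $\mathbb E_0|L(F+G')-1|\le C(\eta+\delta)$. Apply Fubini's theorem and Markov's inequality. ∎

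## 7. Proofs of the limit theorems

In each proof the normalizing constant is, in probability, at least a fixed power of $1/n$. We therefore discard contributions that can be made $O_P(n^{-\gamma})$ for arbitrary $\gamma$. These include the term $e^{-cn}$ in Lemma 6.1 and, by Lemma 6.3, the measures without a core.

### 7.1. Proof of Theorem 4.3

Write $\tau=\vartheta_n$, $x=\tau\log n$ and $z_n=\tau^t\delta^De^{-\tau(\log n-\Lambda_n)}$.

*Step 1: the normalizing constant.* The $\mathbb P_\tau$-probability that every atom has $w\le\eta^3u_n(\theta)$ is at least $c_\eta e^{-\tau(\log n-\Lambda_n)}$. Given this event, $U$ has mean at most $\tau\eta^3$, so $U\le\eta^2$ with probability at least $\frac12$ when $\eta$ is small. Add a core from $\mathcal B_\eta$; it is the only core of the resulting measure. The Mecke formula and Lemma 6.6 give
$$z_n/Z_n(\tau)=O_P(1).\tag{7.1}$$

In the other direction,
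$$\mathbb E_\tau e^{-cnP_{G_-}(B_n)}=\exp\Big(-\tau\int_{w\le\delta}\big(1-e^{-cnwP_\theta(B_n)}\big)d\nu\Big)\le C\exp\Big(-\tau\int\log\frac{\sqrt n}{r_n}\,d\pi\Big).$$
Conditioning on $G_-$ and applying Lemma 6.4, we obtain, uniformly for bounded $\tau$,
$$\mathbb E_\tau[\Phi(G);\text{core}]\le C(1+x)^Ke^{\tau\Delta_n}z_n.\tag{7.2}$$

*Step 2: a Poisson number of undetectable clusters.* Choose $\omega=\omega_n$ with $\Delta_n+\log\log n=o(\omega)$ and $\omega=o(\sqrt{\log n})$. Let
$$\mathcal J=\{(w,\theta):e^\omega/n<w\le e^{-\omega}u_n(\theta)\},\qquad\text{so that}\quad\nu(\mathcal J)=\Lambda_n+O(\omega).$$
Write $G=G^\circ+G^{\mathcal J}$, separating the atoms outside and inside $\mathcal J$. Let $J$ be the number inside. Call an atom *tiny* if $w\le e^{-\omega}/n$.

We may assume that $U(G^{\mathcal J})\le e^{-\omega/2}$, and that the tiny atoms have total mass at most $e^{-\omega/2}/n$. Indeed, after multiplication by $e^\omega$ and $ne^\omega$ respectively, these are Poisson sums with terms at most $1$ and mean at most $\tau$. Each exceeds $e^{\omega/2}$ with probability at most $\exp(C-e^{\omega/2})$, which is smaller than every power of $1/n$. By (4.1), we then have $J\le n$ and $\Phi(G^\circ)\le C\Phi(G)^{1/2}$.

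Select a core of $G^\circ$ by a fixed rule. Let $T^\circ$ be $t$ plus the number of occupied atoms of $G^\circ$ outside the core. Then $T=T^\circ+J$ unless a core atom or an atom in $\mathcal J$ is empty. Under sampling from $\bar G$ with $|G|\le2$, that has probability at most $(t+n)\exp(-e^\omega/2)$.

Now compare the two measures
$$L(G)\Pr(T\in\cdot\mid G,X_{1:n})\qquad\text{and}\qquad L(G^\circ)\Pr(T^\circ+J\in\cdot\mid G^\circ,J,X_{1:n}),$$
where the second allocates the observations among the atoms of $G^\circ$ only. Their expected $\ell^1$ distance on $\mathcal E$ is $O(e^{-\omega/4})$ by (6.4) and Lemma 6.5. It is also $O(\Phi(G)^{1/2})$ by Lemma 6.1. Hence it is $O(e^{-\omega/8}\Phi(G)^{1/4})$, and by (7.2) its $\mathbb P_\tau$-expectation is $o(z_n)$.

Under $\mathbb P_\tau$, the count $J$ is independent of $G^\circ$. By (7.1), the posterior of $T_n$ is thus within $o_P(1)$ in total variation of the convolution of $\mathrm{Poisson}(\tau\nu(\mathcal J))$ with the normalization of
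$$\mathbb E_\tau\big[L(G^\circ)\Pr(T^\circ\in\cdot\mid G^\circ,X_{1:n});\text{core}\big].$$

Let $Y$ count the atoms that are neither tiny nor in $\mathcal J$. A tiny atom is occupied with probability $O(e^{-\omega/2})$. Taking a geometric mean with Lemma 6.1 as above, we may therefore assume $t\le T^\circ\le Y$.

*Step 3: the other clusters.* Let $\mathcal R$ be the region of atoms counted by $Y$. It lies in $\{e^{-\omega}<nw\le e^\omega\}\cup\{w>e^{-\omega}u_n\}$, so
$$\int_{\mathcal R\cap\{w\le\delta\log^3n\}}e^{-cnwP_\theta(B_n)}\,d\nu\le3\omega+\Delta_n+O(\log\log n)=O(\omega).\tag{7.3}$$
Passing to subsequences, we may assume that $x\to\infty$ or that $x$ is bounded.

*Suppose $x\to\infty$.* Insert the factor $2^Y$ in the derivation of (7.2). For $G_+$, this doubles $\tau$ and multiplies the expectation by $e^{\tau\bar\nu(\delta)}\le C\delta^{-\tau}$, so Lemma 6.4 gives a bound of the same form as before. For $G_-$, it multiplies the expectation by at most $e^{C\tau\omega}$, by (7.3). Thus
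$$\mathbb E_\tau[2^Y\Phi(G);\text{core}]\le C(1+x)^Ke^{C\tau\omega}z_n .$$
Since $\tau\omega=o(\sqrt x)$, the event $\{Y>\epsilon\sqrt x\}$ contributes $o_P(z_n)$ for every $\epsilon>0$. A Poisson law with mean of order $x$ changes by $O(\epsilon)$ in total variation when it is shifted, or its mean is altered, by at most $\epsilon\sqrt x$. This proves the approximation in this case.

*Suppose $x$ is bounded.* Now $z_n\asymp\tau^t\delta^D$ and $\tau\omega\to0$, so it suffices to show that $\{Y>t\}$ contributes $o_P(z_n)$. By the Mecke formula,
$$\mathbb E_\tau[\Phi(G);\text{core},Y>t]\le\tau^{t+1}\,\mathbb E_\tau\int_{\mathcal R}\int_{\mathcal M}\Phi\big(F+(w,\theta)+G\big)\,\nu^t(dF)\,\nu(dw,d\theta).$$
Since $\tau=O(1/\log n)$, we need the double integral to be $o(\delta^D\log n)$, uniformly in $G$. For the part with $w\le\delta\log^3n$, this follows from (6.2) and (7.3).

Call an atom with $w>\delta\log^3n$ *compatible* if
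$$\|P_F+wP_\theta+P_G-P_0\|\le\delta\log n\quad\text{for some }F\in\mathcal M .$$
The incompatible atoms contribute a negligible amount. If there are compatible atoms, choose one, $(w',\theta')$ with core $F'$, such that $w'\le2w$ for every compatible $(w,\theta)$. Then
$$\|P_F-P_{F'}+wP_\theta-w'P_{\theta'}\|\le2\delta\log n=o(w).$$
By (6.1), $|F-F'|=O(w)$, and so $P_\theta$ is within $o(1)$ of the space $\mathcal V+\mathbb RP_{\theta'}$.

Any $D+2$ such measures have a linear combination, with unit coefficient vector, of norm $o(1)$. By Condition 4.1(3), the compatible locations therefore have $\pi$-measure $o(1)$, uniformly in $G$. The compatible atoms have $\nu$-measure $o(\log n)$, and (6.2) completes the proof of the approximation.

*Step 4: the probability of $t$.* Take $\tau=1/\log n$. Then $Z_n(\tau,t)/Z_n(\tau)\to e^{-\kappa}$, and $Z_n(\tau)$ has exact order $\tau^t\delta^D$ in probability, by (7.1) and (7.2). So (2.3) gives
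$$\log\big(C_nW_n(t)/\delta^D\big)=O_P(1).\tag{7.4}$$
For fixed $\vartheta$, we have $p(T_n=t\mid X_{1:n})=C_n(n+1)^{-\vartheta}\vartheta^tW_n(t)/Z_n(\vartheta)$. The last assertion of the theorem follows from (7.1), (7.2) and (7.4). ∎

### 7.2. Proof of Theorem 4.4

Apply Theorem 4.3 with $\vartheta_n=R/\log n$. For every $R>0$, in probability,
$$\sum_{j\ge0}R^j\left|\frac{W_n(t+j)}{(\log n)^jW_n(t)}-\frac{\kappa^j}{j!}\right|\to0,\qquad\frac{(\log n)^{t-i}W_n(i)}{W_n(t)}\to0\quad(1\le i<t).\tag{7.5}$$

(a) The contribution of $(\tau,T_n=i)$ is $C_n\Gamma(n)\,\tau^iW_n(i)\,\Pi(d\tau)/(\tau)_n$. Put $x=\tau\log n$. Uniformly for $x\le R$, we have $\Gamma(n)/(\tau)_n\sim e^{-x}/\tau$.

Divide the contribution by $C_nW_n(t)(\log n)^{-b}$. By (7.5), on $\{x\le R\}$ the resulting measure on $(x,\,j=i-t)$ converges in total variation to a constant multiple of
$$x^{b-1}e^{-x}\frac{(\kappa x)^j}{j!}\,dx,\qquad j\ge0 .$$
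Integrating over $x\in(0,\infty)$ and normalizing gives the stated law. By (7.4), it remains to show that $\{x>R\}$ contributes an arbitrarily small multiple of $\delta^D(\log n)^{-b}$ when $R$ is large.

Fix a large $\tau_1$. For $\tau\le\tau_1$ we have $c_n(\tau)\le C/\tau$. Since $\Lambda_n+\Delta_n\le\log(2\sqrt n)$, the right side of (7.2) is at most $C\tau^t\delta^D(1+x)^Ke^{-x/2}$. So on $\mathcal E$, the expected contribution of $R/\log n<\tau\le\tau_1$ is at most
$$C\delta^D(\log n)^{-b}\Big(\int_R^\infty x^{b-1}(1+x)^Ke^{-x/2}\,dx+o(1)\Big).$$

Now let $\tau>\tau_1$. The mass $|G|\sim\mathrm{Gamma}(\tau,1)$ is independent of $\bar G$, and $c_n(\tau)\mathbb E_\tau\phi_n(|G|)=C_n\Gamma(n)\le C$. As in Lemma 6.1,
$$\mathbb E_0[1_{\mathcal E}c_n(\tau)Z_n(\tau)]\le C\,\mathbb P_\tau(\|P_{\bar G}-P_0\|\le\delta\log n)+Ce^{-c\log^2n}.$$
The moment assumption lets us discard $\tau>n^{1/8}$, and Chernoff's bound then lets us discard $|G|>2n^{1/8}$. The displayed event now implies $\|P_G-yP_0\|\le3n^{-3/8}\log n$ for one of at most $n$ grid points $y$.

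By Lemma 6.2, with $K$ large, this occurs together with $w_*>n^{-1/8}$ with probability $O(n^{-D})$. By (6.3), $\mathbb P_\tau(w_*\le n^{-1/8})=O(n^{-\tau_1/9})$. Taking $\tau_1=9D$ proves (a).

(b) Put $b_n=(n-1)!\,V_n(t)$ and $\rho_n=V_n(t+1)/V_n(t)$. Then
$$b_n=\int\tau^{t-1}\prod_{i=1}^{n-1}(1+\tau/i)^{-1}\,\Pi(d\tau)=O\big((\log n)^{1-t}\big),$$
because the coefficient of $\tau^{t-1}$ in $\prod_i(1+\tau/i)$ is asymptotic to $(\log n)^{t-1}/(t-1)!$.

The identity $V_{n-1}(t)=(n-1)V_n(t)+V_n(t+1)$ gives $b_{n-1}/b_n=1+\rho_n/(n-1)$. Hence
$$\sum_{i=t+1}^n\frac{\rho_i}{i-1}\ge(t-1)\log\log n-C,$$
and so $\limsup\rho_n\log n\ge t-1$. By (7.5), the posterior odds of $t+1$ against $t$ are $(\kappa+o_P(1))\rho_n\log n$. ∎

### 7.3. Proof of Theorem 4.5

Put $b=t+\vartheta/\sigma>0$. In case (a), take $B_n=\varnothing$ and $\tau_n=\delta^\sigma$. In case (b), take $\tau_n=1/(n^\sigma\beta_n)$.

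In case (b), Cauchy–Schwarz gives $\tilde s_n\le2\sqrt n/P_\theta(B_n^c)$. Since $\beta_n\to0$, it follows that $\int\tilde s_n^{-\sigma}d\pi\ge c\delta^\sigma$, and so $\tau_n=o(\delta^\sigma)$. In both cases $\tau_nn^\sigma\to\infty$.

*Step 1: the scale of $\tau$.* We have $\mathbb E_0Z_n(\tau)\le\min\{1,e\,\mathbb E_\tau|G|\}=\min\{1,e\tau\}$. As $\vartheta/\sigma>-1$, we may discard $\tau>\log^2n$, and also $\tau<n^{-\gamma}$ for large $\gamma$.

In case (b), (2.2) gives
$$\mathbb E_\tau e^{-cnP_{G_-}(B_n)}\le\exp\big(-\tau(cn^\sigma\beta_n-C\delta^{-\sigma})\big)\le e^{-c\tau/\tau_n}.$$
So in both cases Lemma 6.4 yields $\mathbb E_\tau[\Phi(G);\text{core}]\le C\tau^t\delta^D(1+\tau/\tau_n)^{-b-1}$. For large $R$, the values $\tau\notin[\tau_n/R,R\tau_n]$ thus contribute an arbitrarily small multiple of $\tau_n^b\delta^D$.

*Step 2: the normalizing constant.* In case (a), $u_n\ge(n\chi)^{-1/2}$, so
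$$\mathbb E_\tau[1\wedge U(G)]\le C\tau\int u_n^{-\sigma}d\pi\le C\tau/\tau_n .$$
For $\tau\le\eta^3\tau_n$, we get $U\le\eta^2$ with probability at least $1-C\eta$. Add a core from $\mathcal B_\eta$ and apply Lemma 6.6. This shows that the normalizing constant is at least $\tau_n^b\delta^D/O_P(1)$. Hence $\log(\tau/\tau_n)$ is tight under the posterior.

In case (b), define $\tilde U$ like $U$, with $\tilde s_n/n$ in place of $u_n$. The same calculation shows that, for some $\eta_n\to0$, the set
$$\mathcal S=\{G':\tilde U(G')\le\eta_n,\ |G'|\le\delta\}$$
has $\mathbb P_\tau$-probability tending to one, uniformly in $\tau\le R\tau_n$. By the Mecke formula and (6.2), measures $F+G'$ with $F\in\mathcal M$ and $G'\notin\mathcal S$ contribute $o(\tau^t\delta^D)$ to $\mathbb E_0[1_{\mathcal E}Z_n(\tau)]$.

If $G'\in\mathcal S$, then $F$ is the only core of $F+G'$, and on $\mathcal E$,
$$L(F+G')=e^{-nP_{G'}(B_n)}\,L(f_F+f_{G'}1_{B_n^c}).$$
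By the analogue of (6.4) and Lemma 6.5, replacing the last factor by $L(F)$ causes an expected error $o(1)$. By Lemma 6.1, the error is also $O(\Phi(F+G')+\Phi(F))$. Taking a geometric mean and using (6.2), the integrated error is $o(\delta^D)$.

Put $I_n=\int_{\mathcal M}L(F)\,\nu^t(dF)$. It has exact order $\delta^D$ in probability, by Lemmas 6.1 and 6.6 and (6.2). We have shown that
$$Z_n(\tau)=\tau^tI_n\,\mathbb E_\tau e^{-nP_G(B_n)}=\tau^tI_n\exp\big(-\tau/(\sigma\tau_n)+O(\tau)\big),$$
up to an error whose expected modulus on $\mathcal E$ is $o(\tau^t\delta^D)$, uniformly on $[\tau_n/R,R\tau_n]$. Together with Step 1, this shows that the posterior of $\tau/(\sigma\tau_n)$ converges to $\mathrm{Gamma}(b,1)$.

*Step 3: from $\tau$ to $T$.* Let $\tau\in[\tau_n/R,R\tau_n]$, and write $G=F+G'$ with $F$ a core. By Lemma 6.1 we may assume $\big||G|-1\big|\le\delta\log n$.

Under sampling from $\bar G$, the occupancy indicators are negatively correlated. So $T$ has variance at most its mean, and its mean is $(1+o(1))Y+O(1)$, where $Y=\sum_{G'}(1-e^{-nw})$. Under $\mathbb P_\tau$, the sum $Y$ has mean $\tau\psi(n)\to\infty$ and variance at most its mean.

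By Chebyshev's inequality, the probability of $\{|T/(\tau\psi(n))-1|>\epsilon\}$ is therefore at most a function $g(G')$ with $\mathbb E_\tau g\to0$. By the Mecke formula, Lemma 6.1 and (6.2), this event contributes at most
$$C\tau^t\,\mathbb E_\tau\int_{\mathcal M}\sqrt{g(G')\Phi(F+G')}\,\nu^t(dF)=o(\tau^t\delta^D).$$
Thus $\sigma T_n/(\tau n^\sigma)\to1$ under the posterior, and both assertions follow from Step 2. ∎

## Appendix. Proof of Proposition 5.1

### A.1. Regularity

Conditions 3.1(1) and (2) are immediate. The smoothness in Condition 4.1(1) is standard for exponential families. The bound on $P_{\theta_i^0}(p_\theta<p_{\theta_i^0}/2)$ follows from Markov's inequality, since the sufficient statistic has all moments.

Distinct members of each family are linearly independent. Apart from the gamma family, the $D$ functions in Condition 4.1(1) are independent polynomials times distinct exponentials, so they too are independent. For the gamma family they span the same space as the functions $x^{a_i^0-1}e^{-b_i^0x}\{1,x,\log x\}$. These are dependent exactly in the excluded case.

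### A.2. Identifiability and independence

Let $\zeta$ denote $(\mu,\Sigma)$ for the normal family, $(a/b,1/b)$ for the gamma family, and the mean for the other families. It is a rational function of $\theta$, and every moment of $P_\theta$ is a polynomial in $\zeta$.

The closure of the range of $\zeta$ is semialgebraic, and its boundary points give point masses or singular normal laws. Finite mixtures over this closure are determined by their moments, and the only one equal to $P_0$ is $G_0$.

For a signed measure with $\|Q\|\le1$ and a monomial $x^\beta$ of degree at most $J$,
$$\Big|\int x^\beta dQ\Big|\le C\|Q\|^{1/(J+1)}\Big(1+\int|x|^{J+1}d|Q|\Big).\tag{A.1}$$
To see this, integrate by parts on the cube of radius $\|Q\|^{-1/(J+1)}$, and use the moment of order $J+1$ outside it.

*Condition 4.1(2).* Regard a measure with $K$ atoms as a point $y=(w_i,\zeta_i)_{i\le K}$. Let $\Psi(y)$ list the differences between the moments of $P_G$ and $P_0$ up to order $J$. By Hilbert's basis theorem, for large $J$ the equation $\Psi(y)=0$ forces all moments to agree, and hence $G=G_0$.

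Let $g_i$ be continuous semialgebraic bump functions with small disjoint supports, equal to $1$ near $\zeta_i^0$. Put
$$\varphi(G)=\sum_i\Big|\int g_i\,dG-w_i^0\Big|+\int\min_i|\zeta-\zeta_i^0|\,dG .$$
We use the Łojasiewicz inequality (Bochnak et al., 1998, Proposition 2.6.2 and Theorem 2.6.6). For continuous semialgebraic functions on a closed semialgebraic set, if $\varphi$ vanishes wherever $\Psi$ does, then $|\varphi|^C\le C|\Psi|(1+|y|)^C$ for some $C$. With (A.1), this gives
$$\varphi(G)\le CR^C\|P_G-P_0\|^c\quad\text{if all }|\zeta_i|\le R,\ R\ge1,\text{ and }\|P_G-P_0\|\le1.\tag{A.2}$$

Next, if $|\zeta|\ge R$ with $R$ large, there is a set $E$, the complement of a box, with $P_\theta(E)\ge c$ and $P_0(E)\le CR^{-c}$. Apart from the gamma family, take the complement of $[-R^{1/4},R^{1/4}]^d$. The claim is then clear for normal laws, and follows from the Paley–Zygmund inequality for the others.

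For the gamma family, take the complement of $[R^{-1/4},R^{1/4}]$. If $1/b<R^{3/4}$, then $a\ge1$ and the mean is at least $R/2$, so Paley–Zygmund applies again. Otherwise, the density of $\log X$ shows that $[R^{-1/4},R^{1/4}]$ has at most $e$ times the probability of $[R^{1/4},R^{3/4}]$.

Consequently, when $\|P_G-P_0\|\le\epsilon$, any atom with $|\zeta|\ge R$ has weight at most $C(\epsilon+R^{-c})$.

Take $M$ large, and put $R_i=\epsilon^{-M^{i-K-1}}$ for $0\le i\le K+1$. For some $i\le K$, no atom has $R_i<|\zeta|\le R_{i+1}$. Delete the atoms with $|\zeta|>R_{i+1}$. The remainder $G'$ satisfies $\|P_{G'}-P_0\|\le CR_i^{-cM}$, so (A.2) gives $\varphi(G')\le C/R_0$.

Since $1/R_0$ is a positive power of $\epsilon$, Condition 4.1(2) follows. The argument also shows that $G\to G_0$ weakly as $\epsilon\to0$. This gives Condition 3.1(3) for the continuous families, by Pólya's theorem and the $L^1$-continuity of $\theta\mapsto p_\theta$.

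*Condition 4.1(3).* Any nonzero polynomial $q$ in $(\theta_1,\dots,\theta_m)$ satisfies $\Pr(|q|\le\epsilon)=O(\epsilon^c)$. Indeed, this sublevel set has Lebesgue measure at most $CR^C\epsilon^c$ in a ball of radius $R$. Now use Hölder's inequality with $\pi\in L^{1+\epsilon'}$ inside the ball, and the second moment of $\pi$ outside it. It follows that every rational function of the $\theta_i$ has polynomially decaying tails.

By linear independence and moment determinacy, there are $m$ monomials for which $\det[\int x^{\beta_h}dP_{\theta_i}]$ is a nonzero rational function. By (A.1),
$$\min_{|a|=1}\Big\|\sum a_iP_{\theta_i}\Big\|\ge c\,\min\{1,|\det|\}^C\big(1+\max_i|\zeta_i|\big)^{-C}.$$
The condition follows.

### A.3. Condition 4.2

Put $\chi_n=\int_{B_n^c}p_\theta^2/f_0$. The definition of $s_n$ gives $1\le s_nP_\theta(B_n)+s_n^2\chi_n/n$. Therefore
$$\log\frac{2r_n}{s_n}\le\log4+\frac{e_n}2,\qquad e_n(\theta):=\log^+\frac{\chi_n}{\max\{1,nP_\theta(B_n)^2\}}.$$
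By bounded convergence, it suffices to show that $\int e_n\,d\pi=o(\sqrt{\log n})$ and that $\log r_n/\log n\to\min\{\frac12,\rho\}$ pointwise.

*Normal with known covariance, and Poisson.* Take $B_n=\varnothing$. Then $\log\chi\le C(1+|\theta|^2)$, which suffices. This also verifies the hypothesis of Theorem 4.5(a) for compactly supported $\pi$.

*Gamma, exponential and negative binomial.* Let $a_0=\min_ia_i^0$ and $b_0=\min_ib_i^0$. For the gamma family take
$$B_n=\big(0,(n\log n)^{-1/a_0}\big)\cup\big(b_0^{-1}(\log n+C\log\log n),\infty\big),$$
with $C$ large enough that $nP_0(B_n)\to0$.

Put $g(\theta)=1+a+b+|\log(b^a/\Gamma(a))|$, which is $\pi$-integrable. We have $p_\theta(x)=e^{O(g)}x^{a-1}e^{-bx}$. Also $f_0(x)\asymp x^{a_0-1}$ near zero, and $f_0(x)=x^{O(1)}e^{-b_0x}$ near infinity. Direct integration gives
$$\log\chi_n\le(1-2\rho)_+\log n+Cg\log\log n,\qquad\log P_\theta(B_n)\ge-\rho\log n-Cg\log\log n .$$
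The second bound is sharp to first order for each fixed $\theta$. Hence $e_n\le Cg\log\log n$, and both requirements hold.

For the other two families, keep only the right tail of $B_n$. In the negative binomial case use $g=1+b+|\log p|$.

*Normal with unknown covariance.* Put $R=\sqrt{\log n}$, $\epsilon_n=n^{-1}(\log n)^{-d}$ and $B_n=\{f_0<\epsilon_n\}$. Let $q(x)=\frac12\min_ix^{\mathsf T}(\Sigma_i^0)^{-1}x$. The gradient of $\log f_0$ is an average of the gradients of the components' log densities, and this gives
$$\log f_0=-q+O(1+|x|),\qquad|\nabla\log f_0|\le C(1+|x|),\qquad x\cdot\nabla\log f_0=2\log f_0+O(1+|x|).$$
So $B_n^c$ lies in a ball of radius $CR$, and $nP_0(B_n)\to0$. Laplace's method gives $\log P_\theta(B_n)\sim-\rho\log n$.

Let $x_*$ maximize $g=\log(p_\theta^2/f_0)$ over $B_n^c$, so that $\chi_n\le CR^de^{g(x_*)}$. There are two cases.

Suppose $x_*$ is on the boundary, so that $f_0(x_*)=\epsilon_n$ and $|x_*|\asymp R$. Moving radially outward by $1/R$ lowers $\log f_0$ by a constant. Hence $B_n$ contains a ball of radius $c/R$ within distance $2/R$ of $x_*$. On this ball $p_\theta\ge e^{-C|\theta|}p_\theta(x_*)$. It follows that $\chi_n\le CR^{5d}e^{C|\theta|}nP_\theta(B_n)^2$, and so $e_n\le C(\log\log n+|\theta|)$.

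Suppose instead that $x_*$ is interior. The equation $x_*\cdot\nabla g(x_*)=0$ gives
$$g(x_*)=2\log p_\theta(0)+x_*^{\mathsf T}\Sigma^{-1}\mu+O(1+|x_*|)\le C(1+|\theta|)R.\tag{A.3}$$

In either case $e_n\le C(1+|\theta|)R$. Now fix $\theta$, and note that $g(x)=q(x)-x^{\mathsf T}\Sigma^{-1}x+O(1+|x|)$. If $\rho>\frac12$, then $g$ is bounded above. If $\rho<\frac12$, then $g(x_*)\ge c_\theta R^2$, so (A.3) rules out the interior case for large $n$.

Thus $e_n=O(\log\log n)$ whenever $\rho\ne\frac12$. Since $\rho$ is homogeneous of degree one in $\Sigma^{-1}$, we have $\pi(\rho=\frac12)=0$. Dominated convergence gives $\int e_n\,d\pi=o(R)$.

### A.4. The hypotheses of Theorem 4.5(b)

Consider the normal family, with $B_n$ and $q$ as above. Let $\lambda$ be the smallest eigenvalue of $\Sigma^{-1}$. The Wishart eigenvalue density gives $\pi(\lambda\le x)\asymp x^\alpha$ as $x\downarrow0$.

If $\lambda\le1/\log n$, then $P_\theta(B_n)\ge c$. So $\beta_n\ge c(\log n)^{-\alpha}$.

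Given $\Sigma$, and with $\mu$ integrated out, $X$ is normal with a fixed mean $m_0$ and covariance a fixed multiple of $\Sigma$. Hence
$$\Pr\big(q(X-m_0)\ge\tfrac12\log n\mid\Sigma\big)\le Ce^{-c\lambda\log n}.\tag{A.4}$$
Jensen's inequality, applied conditionally on $\Sigma$, now gives $\beta_n\le C\int e^{-c\lambda\log n}d\pi\le C(\log n)^{-\alpha}$.

Fix $\eta\in(0,\frac16)$. Splitting the integral that defines $\tilde s_n$ at $\ell_\theta=n^{1-\eta}$ gives
$$1/\tilde s_n\le2P_\theta\big(\{\ell_\theta>n^{1-\eta}\}\cap B_n^c\big)+2n^{-\eta/2}.$$
Outside a set of $\pi$-measure $O(n^{-c})$ we have $\sup p_\theta\le n^\eta$. The set in the last display then lies in the shell $\{|q(x-m_0)/\log n-1|\le3\eta\}$.

Given $\Sigma$, the variable $\log q(X-m_0)$ is the logarithm of a $\chi^2_d$ variable plus an independent term. So the shell has conditional probability at most $C\eta$. Taking a geometric mean with (A.4), and using Jensen's inequality again,
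$$\int\tilde s_n^{-\sigma}d\pi\le C\eta^{\sigma/2}(\log n)^{-\alpha}+O(n^{-c_\eta}).$$
Letting $\eta\downarrow0$ shows that the integral is $o(\beta_n)$.

The same argument applies to the exponential family, with $\lambda=b$, $m_0=0$, $q(x)=b_0x$ and $B_n=\{f_0<1/(n\log n)\}$. ∎
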